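\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{question}{The question}

\title{Five body fixed points on $\mathbb{S}^2$ under the Riesz potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find all the equilibria of five equal charges on $\mathbb{S}^2$ under the Riesz potential $r^{-s}$, for every $s>0$. There are two exponents $s_1<s_2$ such that the number of equilibria is exactly three if $s\le s_1$ or $s=s_2$, and exactly four otherwise. This solves a problem posed by Dragnev and Musin. The proof uses the eigenvectors of the Gram matrix, and needs no computer.
\end{abstract}

{\bf Math. Subject Class 2020:} 70F10, 31C20, 52C35

\section{Introduction}

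Let $x_1,\dots,x_5$ be distinct unit vectors in $\mathbb{R}^3$, let $\sigma_{ij}$ be the angle between $x_i$ and $x_j$, and put $R_{ij}=|x_i-x_j|^2=2-2\cos\sigma_{ij}$. For $s>0$ the Riesz energy is
\[
E=\sum\nolimits_{i<j}R_{ij}^{-s/2}.
\]
The case $s=1$ is Thomson's problem for five electrons.

\begin{definition}[Fixed point]
A fixed point is a critical point of $E$. It is collinear if the five bodies lie on a great circle. We count fixed points up to isometry and relabelling.
\end{definition}

\begin{definition}[Mirror pair]
The pair $\{i,j\}$ is a mirror pair if $R_{il}=R_{jl}$ for the three other indices $l$.
\end{definition}

For $u,w\in(-1,1)$, let $X(u,w)$ be the configuration
\[
(0,0,1),\qquad (\pm\sqrt{1-u^2},0,-u),\qquad (0,\pm\sqrt{1-w^2},-w).
\]
It has two mirror pairs. The triangular bipyramid is $X(0,1/2)$, and $X(h,h)$ is a square pyramid.

Most of the literature concerns the global minimum of $E$. Melnyk, Knop and Smith \cite{MKS} observed that it passes from the bipyramid to a pyramid near $s=15.048$. Schwartz proved this with computer assistance for $s<15+25/512$ \cite{S1,S2}, and the limit $s\to\infty$ was found in \cite{BHS}.

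Less is known about the set of all fixed points. For the logarithmic energy it consists of the pentagon, the bipyramid and one pyramid \cite{DLT,DM}. For Riesz energies, Birtea and Com\u{a}nescu \cite{BC} found numerically a further family, which appears at $s=13.5204\ldots$ and meets the bipyramid at $s=21.1471\ldots$. To our knowledge the list has not been proved complete for any $s>0$. Dragnev and Musin \cite[Section 6]{DM} state this as an open problem.

\begin{question}
For given $s>0$, what are all the fixed points of five equal charges on $\mathbb{S}^2$?
\end{question}

Our starting point is the method of Fujiwara and P\'erez-Chavela \cite{FP} for three-body relative equilibria. They replace the inertia tensor by a matrix built from the $\cos\sigma_{ij}$, and show that the force coefficients are products of the components of one of its eigenvectors. For five bodies at rest we use two eigenvectors of the Gram matrix in the same way. Related factorizations are due to Dziobek \cite{Dz} and, for the logarithmic energy, to Dragnev and Musin \cite{DM}. We will show:
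\begin{itemize}
\item Every non-collinear fixed point is of the form $X(u,w)$.
\item Besides the pentagon, the bipyramid and one pyramid, there is exactly one fixed point if $s>s_1$ and $s\ne s_2$, and none otherwise. Here $s_1\in(12.4,14)$ and $s_2\in(21,21.2)$ are roots of explicit equations.
\end{itemize}

In Section \ref{secGram} we factor the matrix of forces, and in Section \ref{secMirror} we obtain the symmetry. Section \ref{secEq} reduces the count to the sign of a determinant, whose harder case is settled in Section \ref{secSign}. We answer the question in Section \ref{secCount}, and close with some remarks in Section \ref{secConc}.

\section{The Gram matrix, and the matrix of forces}\label{secGram}

From here on $k=1+s/2>1$ and $\theta=1/k$. For $i\ne j$ put $S_{ij}=R_{ij}^{-k}$.

\subsection{For any fixed point}

A configuration is a fixed point if and only if there are numbers $S_{ii}$ with $\sum_jS_{ij}x_j=0$ for all $i$. So the columns of $S$ lie in the kernel of the Gram matrix $G=(\cos\sigma_{ij})$. Since $R_{ij}=2-2G_{ij}$, all rows of the product $RS$ are equal. Comparing rows $i$ and $j$ gives
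\begin{equation}\label{rows}
R_{ij}(S_{im}-S_{jm})=\sum\nolimits_{l\ne i,j}(R_{il}-R_{jl})S_{lm}.
\end{equation}
Subtracting the case $m=j$ from the case $m=i$, we get
\begin{equation}\label{neg}
R_{ij}(S_{ii}-2S_{ij}+S_{jj})=\sum\nolimits_{l\ne i,j}(R_{il}-R_{jl})(S_{il}-S_{jl})\le0,
\end{equation}
with equality only for a mirror pair. Five points in $\mathbb{R}^3$ cannot be equidistant, so $S$ has a negative eigenvalue.

\begin{proposition}\label{pentagon}
The only collinear fixed point is the regular pentagon. It is not a local minimum.
\end{proposition}

\begin{proof}
The function $(\sin(\phi/2))^{-s}$ is strictly convex on $(0,2\pi)$. Hence, for a given cyclic order, $E$ is strictly convex in the angles modulo rotation, and has only one critical point. The Hessian of $E$ in the directions normal to the plane is $sS$.
\end{proof}

\subsection{For non-collinear fixed points}

Now the $x_i$ span $\mathbb{R}^3$, so $G$ has rank three. For $v=(a,b)$ and $v'=(a',b')$ we write $\langle v,v'\rangle=aa'-bb'$.

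\begin{lemma}\label{factor}
There are vectors $v_i=(a_i,b_i)$ with $S_{ij}=\langle v_i,v_j\rangle$, $\sum a_jx_j=\sum b_jx_j=0$, and
\begin{equation}\label{pair}
R_{ij}(v_i-v_j)=\sum\nolimits_{l\ne i,j}(R_{il}-R_{jl})v_l.
\end{equation}
We have $v_i=v_j$ for a mirror pair, and $|a_i-a_j|<|b_i-b_j|$ for any other pair. We may assume
\begin{equation}\label{order}
b_1\le\dots\le b_5,\qquad a_j>|b_j|\quad\text{for } j=2,3,4.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $S$ has rank at most two and a negative eigenvalue. It is not negative semidefinite, since five vectors in a Euclidean plane cannot have pairwise negative products. So $S=aa^T-bb^T$ with independent $a,b\in\ker G$. Then \eqref{pair} follows from \eqref{rows}, and the claims about pairs follow from \eqref{pair} and \eqref{neg}.

Order the bodies by $b_i$. Then $p_i=a_i-b_i$ is non-increasing, $q_i=a_i+b_i$ is non-decreasing, and $2S_{ij}=p_iq_j+q_ip_j$. Changing the sign of all $v_i$ and reversing the labels if necessary, we have $p_3\ge0$. Now $S_{12}>0$ gives $q_2>0$, and then $S_{45}>0$ gives $p_4>0$.
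\end{proof}

These properties are preserved by the boosts $(p,q)\mapsto(\lambda p,q/\lambda)$, $\lambda>0$, and by changing the sign of $b$ while reversing the labels.

The next lemma is an analogue of the perpendicular bisector theorem for central configurations; compare \cite{AFS}.

\begin{lemma}\label{bisector}
Let $i<j$ and $v_i\ne v_j$. Then $S_{il}>S_{jl}$ for the largest index $l\notin\{i,j\}$, and $S_{il}<S_{jl}$ for the smallest one.
\end{lemma}

\begin{proof}
Put $d=v_i-v_j$. Since $p_i>p_j$ and $q_i<q_j$, the number $\langle d,v_l\rangle$ is non-decreasing in $l$. Suppose it is $\le0$ at the largest index outside $\{i,j\}$, which is at least $3$. Then $\langle d,v_3\rangle\le0$, and all the differences $R_{il}-R_{jl}$ in \eqref{pair} are $\ge0$. Take the product of \eqref{pair} with $v_3$. Since $S_{l3}>0$ for every $l$, all these differences vanish. So $d=0$, a contradiction. The other claim is symmetric.
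\end{proof}

For a pair $\{i,j\}$ and $l\ne i,j$, let $-\kappa_l$ be the slope of the chord of $t\mapsto t^{-\theta}$ between $S_{il}$ and $S_{jl}$. If these numbers coincide, we take the tangent. Thus $\kappa_l>0$. Define a quadratic form in the three variables $\tau_l$, $l\ne i,j$, by
\[
Q_{ij}(\tau)=R_{ij}\sum_l\frac{\tau_l^2}{\kappa_l}+\Big\langle\sum_l\tau_lv_l,\sum_l\tau_lv_l\Big\rangle .
\]

\begin{lemma}\label{Q}
If $v_i\ne v_j$, then $\tau_l=R_{jl}-R_{il}$ is a nonzero vector in the kernel of $Q_{ij}$. If $v_i=v_j$, then $Q_{ij}\ge0$ at a local minimum of $E$.
\end{lemma}

\begin{proof}
In the first case $\tau_l=\kappa_l\langle v_i-v_j,v_l\rangle$, and $\sum\tau_lv_l=-R_{ij}(v_i-v_j)$ by \eqref{pair}. So $R_{ij}\tau_l/\kappa_l+\langle\sum\tau_mv_m,v_l\rangle=0$.

In the second case let $n$ be the unit vector along $x_i-x_j$, and replace $x_l$ by $x_l\cos(\epsilon\tau_l)+n\sin(\epsilon\tau_l)$ for $l\ne i,j$. We have $dS_{il}/dG_{il}=2/\kappa_l$ and $(n\cdot x_i)^2=(n\cdot x_j)^2=R_{ij}/4$. Hence $d^2E/d\epsilon^2=sQ_{ij}(\tau)$ at $\epsilon=0$.
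\end{proof}

\section{Mirror symmetry}\label{secMirror}

\subsection{The first mirror pair}

\begin{proposition}\label{first}
Either $v_1=v_2$ or $v_4=v_5$.
\end{proposition}

\begin{proof}
After a boost, $b_3=0$. Then all $a_j=S_{3j}/a_3$ are positive. Reversing the labels if necessary, we have $|b_1|\ge b_5$. We show that $Q_{12}$ is positive definite, so that $v_1=v_2$ by Lemma \ref{Q}.

Lemma \ref{bisector} gives $S_{1l},S_{2l}\ge S_{12}$ for $l=3,4,5$. For $0<t<t'$ we have $t^{-\theta}-t'^{-\theta}\le t^{-\theta}(1-t/t')$, because $\theta<1$. Therefore $R_{12}/\kappa_l\ge\max(S_{1l},S_{2l})$, and
\[
Q_{12}\ge a_2a_3\tau_3^2+S_{14}\tau_4^2+S_{15}\tau_5^2+(a_3\tau_3+a_4\tau_4+a_5\tau_5)^2-(b_4\tau_4+b_5\tau_5)^2 .
\]
Minimize the right side over $\tau_3$, and put $\mu=a_2/(a_2+a_3)$. We obtain a form $N$ in $\tau_4,\tau_5$ with
\[
N_{jj}=a_1a_j+|b_1|b_j-b_j^2+\mu a_j^2\ge a_j(a_1+\mu a_j),\qquad N_{45}=\mu \bar a^2-\bar b^2,
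\]
where $\bar a=\sqrt{a_4a_5}$ and $\bar b=\sqrt{b_4b_5}$. Note that $\bar a>\bar b$, since $S_{45}>0$. By the Cauchy--Schwarz inequality,
\[
\sqrt{N_{44}N_{55}}\ge\bar a(a_1+\mu\bar a)>N_{45}.
\]
It remains to show $\bar a(a_1+\mu\bar a)>-N_{45}$, and for this $a_1\ge(1-2\mu)\bar b$ is enough. That is clear if $a_2\ge a_3$. Otherwise, $S_{12}>0$ and $|b_2|\ge a_3-a_2$ give
\[
a_1>\frac{b_1b_2}{a_2}\ge\bar b\,\frac{a_3-a_2}{a_3+a_2}=(1-2\mu)\bar b .\qedhere
\]
\end{proof}

\subsection{The second mirror pair}

We may now assume $v_1=v_2$ and, after a boost, $b_1=b_2=0$. Then all $a_j$ are positive. Suppose first that $b_3>0$. For $\{i,j,m\}=\{3,4,5\}$, the form $Q_{ij}$ has $\kappa_1=\kappa_2$. Its minimum over $\tau_1=\tau_2$, with $\tau_m=1$, is $b_m^2(\Lambda_m-1)$, where
\[
\Lambda_m=\frac{R_{ij}}{\kappa_mb_m^2}+\frac{a_m^2}{b_m^2}\,\frac{R_{ij}}{R_{ij}+2\kappa_1a_1^2}
\]
and the slopes are those of the pair $\{i,j\}$.

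\begin{lemma}\label{Lambda}
If $v_i\ne v_j$, then $\Lambda_m=1$. If $v_3\ne v_5$, then $\Lambda_5<\Lambda_3$.
\end{lemma}

\begin{proof}
The kernel vector of Lemma \ref{Q} has $\tau_1=\tau_2$, and it has $\tau_m\ne0$ by Lemma \ref{bisector}. This proves the first claim.

Lemma \ref{bisector} also gives $S_{34}\ge S_{35}\ge S_{45}$ and $S_{13}\le S_{14}\le S_{15}$. So $R_{34}\le R_{45}$. Since $t^{-\theta}$ is convex, both slopes $\kappa_m$ and $\kappa_1$ are at least as large for the pair $\{3,4\}$ as for $\{4,5\}$. Finally $b_5>b_3$, and $a_5/b_5\le a_3/b_3$ because $a_3>b_3$ and $a_5-a_3<b_5-b_3$.
\end{proof}

\begin{theorem}[Symmetry]\label{symmetry}
For every $s>0$, a non-collinear fixed point is congruent to some $X(u,w)$.
\end{theorem}

\begin{proof}
If $b_3>0$, Lemma \ref{Lambda} shows that $v_3=v_4$ or $v_4=v_5$. If $b_3=0$, then $b_4x_4+b_5x_5=0$, so $b_4=b_5$ and $v_4=v_5$. Thus there are two disjoint mirror pairs. Their difference vectors are orthogonal to each other, to both midpoints, and to the fifth body. This is the configuration $X(u,w)$.
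\end{proof}

\section{Equations for the symmetric fixed points}\label{secEq}

\subsection{Two curves}

By symmetry, $X(u,w)$ is a fixed point if and only if $\partial E/\partial u=\partial E/\partial w=0$. Put
\[
\beta(t)=2t(2-2t)^{-k},\qquad P=uw,\qquad A=\frac{1+u}{1-P},
\]
and write $\beta_u=\beta(u)$, $\beta_w=\beta(w)$. Up to positive factors, the two derivatives are the left sides of
\begin{align}
2wA^k+\beta_u-1&=0,\label{E1}\\
2u\Big(\frac{1+w}{1-P}\Big)^k+\beta_w-1&=0.\label{E2}
\end{align}
We assume $u\le w$. Then \eqref{E1} forces $w>0$. If $u=0$, the only solution is the bipyramid. If $u=w$, the only solution is the pyramid $X(h,h)$ with
\begin{equation}\label{height}
2h(1-h)^{-k}(1+2^{-k})=1.
\end{equation}
If $u>0$, then $w<1/2$ by \eqref{E1}. If $u<0$, then $w>1/2$ by \eqref{E2}.

For $u\ne0$ the equations say $\Gamma(u)=\Gamma(w)=k\log(1-P)-\log|2P|$, where
\[
\Gamma(t)=k\log(1+t)-\log|t|-\log|1-\beta(t)| .
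\]
We have $t\Gamma'(t)=f(t)+g(t)-1$ with
\[
f(t)=\frac{kt}{1+t},\qquad g(t)=\frac{\beta(t)}{1-\beta(t)}\Big(1+\frac{kt}{1-t}\Big).
\]
On $(0,1/2)$, the function $f+g$ increases from $0$ to $\infty$. So $\Gamma$ has a single minimum there, at some $t_*$, and tends to $+\infty$ at both ends. On $(-1,0)$ and on $(1/2,1)$ we have $f+g<0$, and $\Gamma$ maps each of these intervals monotonically onto $\mathbb{R}$.

Hence $\Gamma(u)=\Gamma(w)=\lambda$ defines two curves parametrized by $\lambda$:
\[
C_+:\ 0<u<t_*<w<\tfrac12,\qquad\qquad C_-:\ -1<u<0,\quad\tfrac12<w<1 .
\]
The remaining fixed points are the zeros on $C_\pm$ of
\[
F(\lambda)=\lambda+\log|2P|-k\log(1-P).
\]
Define
\[
c=\frac{kP}{1-P},\quad H_t^0=c+f(t),\quad H_t=H_t^0+g(t),\quad \delta=H_uH_w-(1+c)^2 .
\]
The number $\delta$ is the Jacobian determinant of the two equations above, in the variables $\log|u|$ and $\log w$. Differentiation gives
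\begin{equation}\label{Fprime}
F'(\lambda)=\frac{\delta}{u\Gamma'(u)\;w\Gamma'(w)} .
\end{equation}

\subsection{The sign of the determinant}

\begin{proposition}\label{sign}
Let $(u,w)$ solve \eqref{E1} and \eqref{E2}.
\begin{itemize}
\item[(a)] If $0<u<w$, or if $u=w$ and $k\le7.2$, then $\delta<0$.
\item[(b)] If $u<0$, then $\delta>0$.
\end{itemize}
\end{proposition}

We will use the notation $y=1-2w$ and $\rho=w/(1-w)$, and the identities
\begin{equation}\label{ids}
c=\frac{kw(A-1)}{1+w},\qquad H_u^0=\frac{k(A-1)}{1+u},\qquad H_w^0=\frac{kwA}{1+w},\qquad H_u^0H_w^0=\frac{c^2}{P}.
\end{equation}
Equation \eqref{E1} reads
\begin{equation}\label{E1y}
y=\beta_u+2w(A^k-1).
\end{equation}

\begin{proof}[Proof of (b)]
Here $A<1$ and $\beta_u<0$. By \eqref{E1}, the number $\xi=-k\log A$ is less than $\log2$. Also $-\log A\ge|u|(1+w)\ge3|u|/2$. By convexity of $e^{-\xi}$,
\[
1-k|u|\ge1-2\xi/3\ge e^{-\xi}=A^k .
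\]
In particular $-1<c<0$. Since $1-\beta_u=2wA^k$, we also get $-g(u)\ge|\beta_u|/(2w)$. Bernoulli's inequality gives $-H_u^0\ge1-A^k$. By \eqref{E1y}, therefore, $-H_u\ge|y|/(2w)$.

Next, $H_w^0<k\rho/3$, and $\beta/(\beta-1)\ge1/2+1/\log\beta$ for $\beta>1$. Hence $-H_w>(1+k\rho)/\log\beta_w$. Finally,
\[
\frac{|y|}{2w}(1+k\rho)=\frac{|y|}{1+|y|}+\frac{k|y|}{1-|y|}\ge\log(1+|y|)-k\log(1-|y|)=\log\beta_w ,
\]
since the difference is at least $ky^2/2-y^2/2$. So $H_uH_w>1>(1+c)^2$.
\end{proof}

\section{The determinant for $u>0$}\label{secSign}

In this section we prove Proposition \ref{sign}(a). The decimal numbers below are values of elementary functions at the stated points, rounded in the safe direction. By \eqref{ids}, we must show
\begin{equation}\label{goal}
(k-2)c+T_1+T_2<1,\qquad T_1=g(u)H_w^0,\quad T_2=g(w)H_u .
\end{equation}

\subsection{Bounds from the first equation}

\subsubsection*{The term $T_1$}
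Since $A\ge1/(1-u)$, equation \eqref{E1} gives $2u(1-u)^{-k}(1+2^{-k})\le1$. It follows that
\begin{equation}\label{ubound}
u\le\tfrac14\quad(k\ge1),\qquad u\le\tfrac15\quad(k\ge4),\qquad u\le\tfrac16\quad(k\ge6).
\end{equation}
For $u\le1/4$, the function
\[
r_k(u)=\frac{g(u)}{u}=\frac{2\,(1+ku/(1-u))}{(2-2u)^k-2u}
\]
increases in $u$ and decreases in $k$. Since $H_w^0\le c/u$, we have
\[
T_1\le c\,r_k(u),\qquad (k-2)c+T_1\le Kc,\quad\text{where } K=k-2+r_k(u).
\]

\subsubsection*{The number $c$}
Let $k\ge n\ge2$ and $\xi=(2w)^{1/n}$. From $A^k<1/(2w)$ we get $c<n\xi^{n-1}(1-\xi)/(2+\xi^n)$. The arithmetic-geometric mean inequality then gives
\[
c\le0.34\,y\quad(k\ge2),\qquad c\le y/3\quad(k\ge3).
\]
It also gives $c\le C$ whenever $2C\big((n+C)/(n-1)\big)^{n-1}\ge1$. Thus we may take $C=0.225,\ 0.2,\ 0.18,\ 0.175,\ 0.172$ for $n=2,3,5,6,7$.

\subsubsection*{The term $T_2$}
We have $H_u^0\le A^k-1$. Also $1+ku/(1-u)\le(1-u)^{-k}\le A^k$, so $g(u)\le\beta_u/(2w)$. By \eqref{E1y}, $H_u\le y/(2w)$. Therefore
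\[
T_2\le t_k(y):=\frac{1+k\rho}{1+\big((1+y)^k-1\big)/y},\qquad\rho=\frac{1-y}{1+y}.
\]
This function decreases in $k$ and in $y$. For an integer $n$, write the denominator of $t_n$ as $\sum e_jy^j$, with $e_0=n+1$ and $e_j=\binom n{j+1}$ for $j\ge1$. Then
\[
\frac{1-t_n(y)}{y}=\frac{\sum e_{j+1}y^j+2n/(1+y)}{\sum e_jy^j}.
\]
This decreases in $y$, because the ratios $e_{j+1}/e_j$ decrease.

For $k\ge6$ there is a better bound, $H_u\le z:=-\log(2w)$. Indeed, $z\ge k\log A+\beta_u$ by \eqref{E1}. Using $u\le1/6$ and $P\le u/2$, we find
\begin{align*}
k\log A-H_u^0&\ge\frac k2\Big(\frac{u^2}{(1+u)^2}-\frac{P^2}{(1-P)^2}\Big)\ge0.21\,ku^2,\\
g(u)-\beta_u&=\frac{\beta_u}{1-\beta_u}\Big(\beta_u+\frac{ku}{1-u}\Big)\le0.12\,ku^2 .
\end{align*}
Put $\zeta=-\log\beta_w=z+k\log(2-2w)$ and $D(w)=\log(2-2w)-z\rho$. Then $D'=-z/(1-w)^2<0$ and $D(1/2)=0$. So for $k\ge6$,
\begin{equation}\label{mbound}
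T_2\le m(k,w):=\frac{\zeta-kD(w)}{e^\zeta-1}\le\frac{\zeta}{e^\zeta-1}.
\end{equation}
The function $(\zeta-d)/(e^\zeta-1)$ decreases for $\zeta\ge d+1$. Hence $m(k,w)\le m(k',w')$ for $k\ge k'$ and $w\le w'$, provided that $\zeta-kD\ge1$ at $(k',w')$. This holds at all the points $(k',w')$ used below.

\subsection{The case $k\le7.2$, and the case $k\le8.4$, $w\ge0.3$}

Let first $k\le2$. From $1.5^{k-1}\ge1+0.4(k-1)$ we get
\[
K\le k-2+\frac{10(3+k)}{3(2+3k)}\le2.1,
\]
where the last step uses convexity in $k$. Since $P\le1/8$, we have $\beta_u\ge u/2\ge7c/(32w)$. So \eqref{E1y} gives
\[
y\ge\Big(2+2w+\frac7{32w}\Big)c>2.1\,(2-2w)\,c .
\]
Thus $Kc<y/(1+y)=1-t_1(y)$, which proves \eqref{goal}.

Now let $k\in[k',k'']$, as in a row of the table below. The column $\bar K$ bounds $k''-2+r_{k'}(u)$, by \eqref{ubound}. Put $n=\lfloor k'\rfloor$, and let $\gamma=0.34$ if $n=2$ and $\gamma=1/3$ otherwise. By the monotonicity of $(1-t_n)/y$, inequality \eqref{goal} holds for $y\le y_1$ if
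\[
\mathrm{I}:=\bar K\gamma y_1+t_n(y_1)<1 .
\]
It holds for $y\ge y_1$ if $\mathrm{II}<1$. Here $\mathrm{II}=\bar KC+t_n(y_1)$ for $k'\le6$, and $\mathrm{II}=\bar KC+m\big(k',(1-y_1)/2\big)$ for $k'>6$.

\[
\begin{array}{c|ccc|cc}
[k',k'']&\bar K&C&y_1&\mathrm{I}\le&\mathrm{II}\le\\\hline
{[2,2.5]}&2.41&0.225&2/3&0.93&0.93\\
{[2.5,3]}&2.63&0.225&2/3&0.98&0.98\\
{[3,4]}&3.40&0.2&0.6&0.97&0.97\\
{[4,5]}&3.66&0.2&0.6&0.93&0.93\\
{[5,6]}&4.45&0.18&0.54&0.97&0.97\\
{[6,6.6]}&4.81&0.175&0.525&0.97&0.97\\
{[6.6,7]}&5.17&0.175&0.49&0.99&0.99\\
{[7,7.2]}&5.34&0.172&0.5&0.991&0.99\\
{[7.2,8]}&6.14&&0.4&0.98&\\
{[8,8.4]}&6.49&&0.4&0.991&
\end{array}
\]
In the last two rows only $y\le0.4$ is claimed. So far we have used only \eqref{E1} and $u\le w$, so the pyramid is included.

\subsection{Bounds from both equations}

From now on $k\ge7.2$ and $u<w$. Write $u=pe^{-\tau}$ and $w=pe^{\tau}$. A bar denotes the mean over $[u,w]$ with respect to $dt/t$. The relation $\Gamma(u)=\Gamma(w)$ says
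\begin{equation}\label{mean}
\bar f+\bar g=1,\qquad\text{and}\qquad \bar g=\frac1{2\tau}\log\frac{1-\beta_u}{1-\beta_w}\ge\frac{\beta_w-\beta_u}{2\tau}.
\end{equation}
Pairing the points $pe^{\pm\xi}$, we obtain
\begin{equation}\label{gain}
\bar f-f(p)=\frac{kp(1-p)}{(1+p)\tau}\int_0^\tau\frac{\cosh\xi-1}{1+2p\cosh\xi+p^2}\,d\xi
\ \ge\ \frac{kp(1-p)\,\tau^2}{6(1+p)(1+u)(1+w)} .
\end{equation}
So $f(p)<1$, that is, $p<1/(k-1)$. Moreover $\bar f$ increases with $\tau$ for fixed $p$, and
\[
\bar f=\frac k{2\tau}\log\frac{1+w}{1+u}\ge\frac{kp\sinh\tau}{\tau(1+p\cosh\tau)} .
\]
Consequently, if $\tau\ge\tau_1$ with $0<\tau_1\le1$, then $(k-1)p\le(1-\bar g)\,\omega$, and
\begin{equation}\label{omega}
(k-2)c\le(k-1)^2P\le(1-\bar g)^2\omega^2,\qquad \omega=\frac{(k-1)\tau_1}{k\sinh\tau_1-\tau_1\cosh\tau_1}.
\end{equation}
The number $\omega$ is less than $1$ and decreases in $k$. Four cases remain.

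\subsubsection{The case $k\ge8.4$, $w\ge0.34$}
Here $K\le k-1.9$. Suppose $\zeta\le2.1$. From $\zeta\ge(k+1)\log(1+y)$ we get $y\le\zeta/(k+1-\zeta)$, so $Kc\le\zeta/3$. The convex function $\zeta/3+\zeta/(e^\zeta-1)$ equals $1$ at $\zeta=0$ and is less than $0.994$ at $\zeta=2.1$. This gives \eqref{goal}.

Suppose $\zeta\ge2.1$. By \eqref{E2},
\[
Kc\le\frac{(k-1.9)kw}{2(1+w)^k}\,(1-\beta_w)\le0.8\,(1-e^{-\zeta}),
\]
since the fraction decreases in $k$ and $w$ in this range. The function $0.8(1-e^{-\zeta})+\zeta/(e^\zeta-1)$ has derivative at most $(1.8-\zeta)e^{-\zeta}<0$. It is less than $0.996$ at $\zeta=2.1$, and \eqref{goal} follows.

\subsubsection{The case $k\ge8.4$, $0.3\le w\le0.34$}
The mean of $f$ over $[w/6,w]$ is at least $8.4\log(26/21)/\log6>1$. Since $f$ increases and $\bar f<1$, we have $w\ge6u$. Then \eqref{omega} gives $(k-2)c\le0.827$. Also $T_1\le(0.4/3)\,r_8(1/6)\le0.012$ and $T_2\le m(8.4,0.34)\le0.146$. The sum is less than $1$.

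\subsubsection{The case $w\le0.3$, $w\ge3u$}
Here $u\le p/\sqrt3<0.094$. Hence $\beta_u\le0.0027$ and $T_1\le0.172\,r_{7.2}(0.094)\le0.0084$.

If $w\ge5u$, then $\omega^2\le0.8664$ and $T_2\le m(7.2,0.3)\le0.118$, so \eqref{goal} holds.

Otherwise we use $\beta_w\le0.0533$ and $kD(w)\ge0.84$. By \eqref{mean} and \eqref{omega},
\[
(k-2)c\le\Omega-L(\beta_w-\beta_u),
\]
where $(\Omega,L)=(0.9348,\,1.32)$ for $3\le w/u\le4$, and $(\Omega,L)=(0.8986,\,1.09)$ for $4\le w/u\le5$. Maximizing over $\zeta$ in \eqref{mbound} gives
\[
T_2-L\beta_w\le\big(1.057(\zeta-0.84)-L\big)e^{-\zeta}\le1.057\,e^{-1.84-L/1.057}.
\]
The last number is at most $0.0482$ and $0.06$ in the two ranges. So the left side of \eqref{goal} is at most $0.996$ and $0.971$, respectively.

\subsubsection{The case $w\le3u$}
Here $\delta$ can be arbitrarily close to $0$, and we compare terms of order $\tau^2$. Put
\[
\varrho=\sqrt{H_u^0/H_w^0}=e^{-\tau}\,\frac{1+w}{1+u}=e^{-(1-\epsilon)\tau}.
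\]
Then $0<\epsilon=2\bar f/k\le5/18$. Since $\sqrt{H_u^0H_w^0}=c/p=c+f(p)$, we have
\[
\sqrt{H_uH_w}\le\tfrac12\big(\varrho H_w+H_u/\varrho\big)=c+f(p)+\tfrac12\big(\varrho g(w)+g(u)/\varrho\big).
\]
By \eqref{mean}, it is enough to prove
\begin{equation}\label{near}
\tfrac12\big(\varrho g(w)+g(u)/\varrho\big)-\bar g<\bar f-f(p).
\end{equation}
Let $p_0=1/6.2$, $\tau_0=\frac12\log3$, $u_0=p_0/\sqrt3$ and $w_0=p_0\sqrt3$. Then $p\le p_0$ and $\tau\le\tau_0$. By \eqref{gain}, the right side of \eqref{near} is at least $0.61\,p\tau^2$.

The series $g(t)=\sum_{n\ge1}g_nt^n$ has nonnegative coefficients. The left side of \eqref{near} equals
\[
\sum_ng_np^n\Big(\cosh\big((n-1+\epsilon)\tau\big)-\frac{\sinh n\tau}{n\tau}\Big)\le p\tau^2\sum_ng_np^{n-1}d_n,
\]
where
\[
d_n=\frac{\cosh\big((n-13/18)\tau_0\big)-1}{\tau_0^2}-\frac{n^2}6 .
\]
We have $-0.13<d_1<0$, and $d_n>0$ for $n\ge2$.

The numbers $g_n/(k-1)^{n-1}$ decrease in $k$. Indeed, with $t=\xi/(k-1)$,
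\[
\frac{g(t)}t=\frac{d}{d\xi}\sum_{j\ge1}\frac{2^{j(1-k)}\xi^j}{j\,(k-1)^{j-1}}\Big(1-\frac\xi{k-1}\Big)^{-jk},
\]
and every Taylor coefficient on the right decreases in $k$. So we may drop the term $n=1$ and then take $k=7.2$ and $p=p_0$. For $k=7.2$ we have $g_1=2^{-6.2}$ and
\[
g(u_0)<0.0045,\quad g(p_0)>0.0187,\quad g(w_0)<0.1588,\quad \sum n^2g_np_0^n>0.219 .
\]
The last sum is $(t\,d/dt)^2g$ at $p_0$. With $\varrho_0=3^{-13/36}$, it follows that
\[
\sum_{n\ge2}g_np_0^{n-1}d_n\le\frac1{p_0}\Big(\frac{\varrho_0g(w_0)+g(u_0)/\varrho_0-2g(p_0)}{2\tau_0^2}-\frac{0.219}6\Big)+0.13\,g_1<0.56 .
\]
This proves \eqref{near}, and completes the proof of Proposition \ref{sign}. \qed

\section{The number of fixed points}\label{secCount}

With $h=h(k)$ given by \eqref{height}, define
\begin{align*}
\eta(k)&=f(h)+g(h)=\frac{kh}{1+h}+2^{-k}\Big(1+\frac{kh}{1-h}\Big),\\
\nu(k)&=(k+1)\Big(\frac{3k}4+2^{-k}\Big)\Big(\frac23\Big)^k .
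\end{align*}

\begin{lemma}\label{thresholds}
On $(1,\infty)$, the function $\eta-1$ has a single zero $k_1\in(7.2,8)$, where it passes from negative to positive. The function $\nu-1$ has a single zero $k_2\in(11.5,11.6)$, where it passes from positive to negative.
\end{lemma}

\begin{proof}
For $k\le7.2$, Proposition \ref{sign}(a) with $u=w$ gives $\eta<1$. We have $h(8)>1/7$, so $\eta(8)>1$. It remains to show that $\eta'>0$ whenever $\eta=1$ and $k\ge7.2$.

At such a point $h<1/(k-1)$. So $\xi=kh/(1-h)<1.4$ and $f(h)>0.98$. Differentiating \eqref{height} gives $h'/h\ge-\xi/(k(1+\xi))$. Hence $\xi'>0$, and the logarithmic derivative of $kh/(1+h)$ is at least $1/(k(1+\xi))$. Thus
\[
\eta'\ge\frac{0.98}{2.4\,k}-2.4\cdot2^{-k}\log2>0 .
\]

On $[1,5]$ we have $\nu>\frac34k(k+1)(2/3)^k\ge1$, by log-concavity. For $k\ge5$ we have $\nu'/\nu\le1/k+1/(k+1)-\log(3/2)<0$. Finally $\nu(11.5)>1>\nu(11.6)$.
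\end{proof}

\begin{theorem}[Classification]\label{main}
Let $s_1=2k_1-2$ and $s_2=2k_2-2$. For every $s>0$, the fixed points are the regular pentagon, the bipyramid, the pyramid $X(h,h)$, and
\begin{itemize}
\item[i)] no other, if $s\le s_1$ or $s=s_2$;
\item[ii)] exactly one other, $X(u,w)$ with $0<u<w<1/2$, if $s_1<s<s_2$;
\item[iii)] exactly one other, $X(u,w)$ with $u<0$ and $w>1/2$, if $s>s_2$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{pentagon} and Theorem \ref{symmetry}, we only have to count the zeros of $F$ on $C_\pm$. They give new shapes, because the disjoint mirror pairs of the bipyramid and of a pyramid give only $(0,1/2)$ and $u=w$.

By \eqref{Fprime} and Proposition \ref{sign}, $F'>0$ at every zero. So each curve carries at most one zero, and the signs of $F$ at its ends decide whether there is one.

As $\lambda\to+\infty$, both curves tend to $(0,1/2)$, and $u\sim\frac12(k+1)(2/3)^ky$. Hence
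\[
F=\log\frac{2wA^k}{1-\beta_u}=-y+\Big(\frac{3k}2+2^{1-k}\Big)u+o(y)=\big(\nu(k)-1\big)y+o(y).
\]
Here $y>0$ on $C_+$ and $y<0$ on $C_-$.

At the other end of $C_-$ we have $F\to-\infty$. So $C_-$ carries one zero if $k>k_2$, and none if $k<k_2$.

At the other end of $C_+$ we have $u=w=t_*$. There $F$ has the sign of $t_*-h$, which is the sign of $1-\eta(k)$. So $C_+$ carries one zero if $k_1<k<k_2$, and none if $k<k_1$ or $k>k_2$.

Since $\delta\ne0$, every zero persists under small changes of $k$. So there is no zero on $C_+$ for $k=k_1$, and none on either curve for $k=k_2$.
\end{proof}

\begin{cor}[Local minima]
Every local minimum of $E$ is the bipyramid or the pyramid $X(h,h)$. It is the bipyramid if $s<s_1$, and the pyramid if $s>s_2$.
\end{cor}

\begin{proof}
The pentagon is excluded by Proposition \ref{pentagon}. For $0<u\le w$, the Hessian determinant of $E$ in $(u,w)$ has the sign of $\delta$. It is negative in case ii), and for the pyramid when $\eta<1$. At the bipyramid, the Jacobian determinant of \eqref{E1} and \eqref{E2} is $4(\nu-1)$, which is negative for $s>s_2$.

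Consider case iii). Choose the boost for which $b=0$ on the pair at height $-u$. Since $\sum b_jx_j=0$, the values of $b$ at the pole and on the other pair are in the ratio $2w:1$. As $2w>1$, the order \eqref{order} can be taken with $v_1=v_2$, $v_3=v_4$ and $0<b_3<b_5$. Lemma \ref{Lambda} gives $\Lambda_5<\Lambda_3=1$. So $Q_{34}$ takes a negative value, and Lemma \ref{Q} excludes a local minimum.
\end{proof}

\section{Conclusions and final remarks}\label{secConc}

Theorem \ref{main} answers the question of the introduction for every $s>0$. In particular, the family found numerically in \cite{BC} accounts for all the additional fixed points.

For $s=1$, five electrons on a sphere have exactly three equilibria, and only the bipyramid is a local minimum. This gives a proof without computer of the theorem of \cite{S1}, and it also excludes metastable states.

The main step is the factorization $S_{ij}=a_ia_j-b_ib_j$ by two eigenvectors of the Gram matrix. It orders the five bodies, and the symmetry then follows from elementary comparisons. Section \ref{secMirror} uses only that $R$ is a convex decreasing function of $S$ and that $SR$ is non-decreasing. The special form of the Riesz potential is needed for the count.

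We have not computed the full Morse indices. The factorization is also available for $d+2$ bodies on $\mathbb{S}^{d-1}$, but we have not classified those fixed points for $d>3$.

\begin{thebibliography}{10}

\bibitem{AFS} A. Albouy, Y. Fu, S. Sun, Symmetry of planar four-body convex central configurations, \emph{Proc. R. Soc. A} 464 (2008), 1355--1365.

\bibitem{BC} P. Birtea, D. Com\u{a}nescu, Newton algorithm on constraint manifolds and the 5-electron Thomson problem, arXiv:1601.04828.

\bibitem{BHS} A. V. Bondarenko, D. P. Hardin, E. B. Saff, Mesh ratios for best-packing and limits of minimal energy configurations, arXiv:1212.6211.

\bibitem{DLT} P. D. Dragnev, D. A. Legg, D. W. Townsend, Discrete logarithmic energy on the sphere, \emph{Pacific J. Math.} 207 (2002), 345--358.

\bibitem{DM} P. D. Dragnev, O. R. Musin, Log-optimal $(d+2)$-configurations in $d$-dimensions, arXiv:1909.09909.

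\bibitem{Dz} O. Dziobek, \"Uber einen merkw\"urdigen Fall des Vielk\"orperproblems, \emph{Astron. Nachr.} 152 (1900), 33--46.

\bibitem{FP} T. Fujiwara, E. P\'erez-Chavela, Three body relative equilibria on $\mathbb{S}^2$, arXiv:2309.06603.

\bibitem{MKS} T. W. Melnyk, O. Knop, W. R. Smith, Extremal arrangements of points and unit charges on a sphere: equilibrium configurations revisited, \emph{Canad. J. Chem.} 55 (1977), 1745--1761.

\bibitem{S1} R. E. Schwartz, The five-electron case of Thomson's problem, \emph{Exp. Math.} 22 (2013), 157--186.

\bibitem{S2} R. E. Schwartz, Divide and conquer: a distributed approach to five point energy minimization, arXiv:2301.05090.

\end{thebibliography}

\end{document}
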